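\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[margin=2.2cm]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\W}{\mathrm{W}}
\newcommand{\OT}{\mathrm{OT}}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\Man}{\mathcal{M}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\core}{core}
\newcommand{\step}[2]{\par\smallskip\noindent--- \textit{Step #1}: #2.\par\noindent}

\title{Exact Transport Plans from Slices and Pivots\\ in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

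\begin{document}
\maketitle

\begin{abstract}
Sliced transport plans are used in place of optimal ones because they can be computed in nearly linear time, at the price of losing optimality. We show that for broad classes of sampled data and for histograms, this price is asymptotically unnecessary. In every fixed dimension, we compute an exact quadratic optimal plan between $N$ weighted points with $\bigO(\log N)$-bit data in time $N^{1+o(1)}$, provided that the source is a histogram or a sample from a bounded density on a cube. Nothing is assumed on the target. In arbitrary dimension $D$, the optimal matching between a Gaussian sample and any polynomially separated point cloud on a compact smooth manifold is recovered from low-dimensional slices, with high probability, in time $\bigO(DN^{1+\varepsilon})$ with constants independent of $D$. When both measures are histograms or samples from bounded densities, a second construction handles every cost $\|x-y\|^p$ with $p>1$, to any polynomial accuracy and up to dimension $o(\log N)$. The proofs route the mass through a sparse network of pivots that approximates the reduced costs. Without any assumption on the source, the problem is already as hard as point-line incidence detection in dimension four.
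\end{abstract}

\tableofcontents

\section{Introduction}

Optimal transport compares two distributions by moving one onto the other \cite{Vil09,PC19}, and in many applications the way in which the mass moves matters more than the resulting distance. Colour transfer, shape registration, multivariate ranks \cite{CGHH17} and the pairing of noise with data in generative modelling \cite{TFM24} all require a plan. For two discrete measures $\mu,\nu$, this means solving the linear programme
$$
\W_2^2(\mu,\nu)=\min_{\pi\in\Pi(\mu,\nu)}\int\|x-y\|^2\,\mathrm{d}\pi(x,y),
$$
where $\Pi(\mu,\nu)$ is the set of couplings and $\|\cdot\|$ is the Euclidean norm. With $N$ atoms in total there are up to $N^2/4$ variables. Even the almost-linear algorithms for minimum-cost flow \cite{CKL22,BCK23} therefore take time $N^{2+o(1)}$ when applied directly.

Slicing \cite{RPDB12} avoids this expense by projecting onto lines, where transport amounts to sorting. Mahey et al.\ \cite{MCG23} and Liu et al.\ \cite{LDB24} lift the one-dimensional plans back to the ambient space. Tanguy, Chapel and Delon \cite{TCD25} extend these constructions to general measures, in particular by gluing two optimal plans along a \emph{pivot} measure carried by a line. Such plans cost one sort per generic direction, but they need not be optimal. The best direction does give an optimal plan for $n$-point clouds in general position in dimension $d\geq 2n-1$ \cite[Section 6.2]{TCD25}, whereas the experiments of \cite[Section 8]{TCD25} show poor matchings on simple non-linear data.

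Exact methods can also exploit the geometry. Multiscale solvers \cite{Mer11,Sch16} work very well in practice, but come without an almost-linear bound on their running time. Sharathkumar and Agarwal \cite{SA12} compute optimal matchings with about $N^{3/2}$ weighted nearest-neighbour operations, whose cost grows quickly with the dimension; see \cite{LR21} for a discussion of this $N^{3/2}$ barrier. For two histograms, Auricchio et al.\ \cite{ABGV18} give a flow formulation with $dN^{1+1/d}$ arcs. Low-rank entropic methods adapt to data on manifolds \cite{ABRN19}, but their cost is polynomial in the inverse accuracy, so they do not give optimal plans in almost-linear time.

Our aim is to obtain the optimal plan itself at almost the cost of a sliced one. We keep both ingredients of \cite{TCD25}, slices and pivots, but the slices have bounded dimension instead of dimension one, and the pivots depend on the dual potentials. We prove three results.
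\begin{itemize}
\item \emph{Fixed dimension, arbitrary target} (Theorem~\ref{thm:fixed}). If the source is a histogram, or a sample from a bounded density on a cube, an exact optimal plan is computed in time $N^{1+o(1)}$. As in Brenier's theorem, only the source has to be non-degenerate.
\item \emph{Arbitrary dimension, target on a manifold} (Theorem~\ref{thm:high}). If the source is a Gaussian or Gaussian-smoothed sample in $\R^D$ and the target lies on an unknown smooth manifold, the problem is solved to any inverse-polynomial accuracy in time $\bigO(DN^{1+\varepsilon})$. For separated targets the output is the exact optimal permutation. This is a computational counterpart of the statistical principle that empirical transport adapts to the simpler of the two measures \cite{HSM24}.
\item \emph{All exponents $p>1$ and growing dimension} (Theorem~\ref{thm:p}). If both measures are histograms or samples from bounded densities on a cube, $\W_p$ is computed to any polynomial accuracy in time $N^{1+o(1)}$ as long as $d=o(\log N)$. This is the whole range in which the sampling resolution $N^{-1/d}$ tends to zero.
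\end{itemize}
We know of no earlier almost-linear bound for these problems in general dimension. The results are asymptotic: the hidden factors are large, and we make no claim of practical speed.

Several ideas are borrowed. Compressing a geometric graph by complete bipartite subgraphs before running a flow algorithm is done in \cite{CCCK24}. Improving approximate dual solutions by iteration is a classical scaling idea, close in our form to \cite{Zuz23}. Our merging lemma is a discrete version of the overlap property of Macbeath regions that underlies economic cap coverings \cite{ELR70,BL88,AFM17}, and we iterate it in the manner of sparse covers \cite{AP90}. The main new statement is Theorem~\ref{thm:network}: for a non-degenerate source, \emph{every} non-negative matrix of reduced costs has a multiplicative approximation of almost-linear size, which can be found in almost-linear time.

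Section~\ref{sec:networks} reduces optimal transport to the construction of such approximations, and Section~\ref{sec:spread} constructs them. The first two results follow in Section~\ref{sec:exact}, and the third is proved in Section~\ref{sec:midpoints}. Section~\ref{sec:barrier} explains why an assumption on the source is to be expected.

\section{Reminders on Duality, and Pivot Networks}\label{sec:networks}

\subsection{Discrete Setting}

We consider $\mu=\frac1U\sum_{i=1}^na_i\delta_{x_i}$ and $\nu=\frac1U\sum_{j=1}^mb_j\delta_{y_j}$, where the $a_i,b_j$ are positive integers with $\sum_ia_i=\sum_jb_j=U$. Points may be repeated. The size of the instance is an integer $N\geq n+m$; the inequality allows us to count the empty bins of a histogram. We write
$$
\U:=\{P\in\R_+^{n\times m}:P\mathbf 1=a,\ P^\top\mathbf 1=b\},\qquad \OT(c):=\min_{P\in\U}\langle c,P\rangle .
$$
The minimum is always attained at an integer matrix, which is a permutation matrix when all masses equal one. Plans are stored as lists of non-zero entries. Operations on integers of $\bigO(\log N)$ bits take unit time.

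A \emph{slack matrix} of an integer matrix $c$ is a matrix $s_{ij}=c_{ij}-u_i-v_j$ with non-negative entries, where the potentials $u,v$ are integer vectors. For all $P\in\U$,
\begin{equation}\label{eqn:shift}
\langle s,P\rangle=\langle c,P\rangle-a\cdot u-b\cdot v,
\end{equation}
so $\OT(s)$ is the duality gap of $(u,v)$. We use two deterministic algorithms on directed graphs with $S$ arcs and integer data of at most $L$ bits.
\begin{itemize}
\item[(F1)] An exact minimum-cost flow can be computed in time $S^{1+o(1)}L^{\bigO(1)}$ \cite[Theorem 1.1]{BCK23}. It can be taken integral, by flow rounding \cite{KP15}.
\item[(F2)] If arc lengths may be negative but there is no negative cycle, the distances from a vertex can be computed in time $S^{1+o(1)}L^{\bigO(1)}$ \cite[Theorem 1.1]{HJS25}.
\end{itemize}

\subsection{Transport Through Pivots}

A pivot receives mass from some sources and redistributes it freely among some targets. It represents a whole rectangle of pairs with a linear number of arcs.

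\begin{definition}\label{def:network}
A \emph{pivot network} is a finite set of pivots $z$, each with sets $I_z\subset\llbracket1,n\rrbracket$, $J_z\subset\llbracket1,m\rrbracket$ and non-negative integer tolls $(\alpha_i^z)_{i\in I_z}$, $(\bar\alpha_j^z)_{j\in J_z}$, such that the rectangles $I_z\times J_z$ cover all pairs. Its \emph{size} is $\sum_z(\#I_z+\#J_z)$ and its cost matrix is
$$
\hat s_{ij}:=\min\{\alpha_i^z+\bar\alpha_j^z:(i,j)\in I_z\times J_z\}.
$$
It has \emph{distortion} $K$ for a matrix $s$ if $s\leq\hat s\leq Ks$ entrywise.
\end{definition}

\begin{prop}\label{prop:flow}
Consider a pivot network of size $S$, such that $U$ and the tolls have at most $L$ bits. In time $S^{1+o(1)}L^{\bigO(1)}$, one can compute an integer plan $P\in\U$ and integer vectors $u',v'$ with
$$
u_i'+v_j'\leq\hat s_{ij}\ \text{ for all }(i,j),\qquad a\cdot u'+b\cdot v'=\langle\hat s,P\rangle=\OT(\hat s).
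$$
\end{prop}
\begin{proof}
Create arcs $i\to z$ of cost $\alpha_i^z$ and $z\to j$ of cost $\bar\alpha_j^z$, with capacity $U+1$. Compute by (F1) an integral minimum-cost flow with supplies $a$ and demands $b$. At each pivot, couple the incoming and outgoing masses monotonically in index order, and let $P$ be the sum of these couplings. This takes $\bigO(S)$ operations.

No arc is saturated, and the residual graph has no negative cycle. Join a new vertex to all others by arcs of length zero, and compute by (F2) the distances $\varphi$ from it. Along each arc of the network, $\varphi$ increases by at most the toll, with equality if the arc carries flow. Set $u_i':=-\varphi(i)$ and $v_j':=\varphi(j)$. Then $u_i'+v_j'\leq\hat s_{ij}$ for all pairs, with equality when $P_{ij}>0$. Weak duality concludes.
\end{proof}

\subsection{From Approximate Networks to Exact Plans}

A large distortion is harmless, as long as networks are available for every slack matrix.

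\begin{prop}\label{prop:boost}
Let $c$ be an integer matrix with $|c_{ij}|\leq H$, where $H,K\geq1$ are integers, and let $L:=\log_2(2HKU)$. Suppose that for every slack matrix of $c$, given by potentials of magnitude $\bigO((H+K)U)$, a pivot network of distortion $K$ with $\bigO(L)$-bit tolls can be constructed in time $S$. Then an integer plan $P$ with
$$
\langle c,P\rangle\leq\OT(c)+3K^2U
$$
can be computed in time $KS^{1+o(1)}L^{\bigO(1)}$. In particular, if $c=\Lambda c'$ with $c'$ an integer matrix and $\Lambda>3K^2U$, then $P$ is optimal for $c'$.
\end{prop}
\begin{proof}
Start from $u_i=0$, $v_j=-H$. Given the current slack matrix $s$, construct a network, apply Proposition~\ref{prop:flow}, and update
$$
u_i\leftarrow u_i+\lfloor u_i'/K\rfloor,\qquad v_j\leftarrow v_j+\lfloor v_j'/K\rfloor .
$$
Then add opposite constants to $u$ and $v$ so that $u_1=0$. The new matrix $s^+$ is non-negative, because $(u_i'+v_j')/K\leq\hat s_{ij}/K\leq s_{ij}$. By \eqref{eqn:shift} and $\hat s\geq s$,
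$$
\OT(s^+)\leq\OT(s)-\OT(\hat s)/K+2U\leq(1-1/K)\OT(s)+2U .
$$
After $t$ rounds the gap is thus at most $2HUe^{-t/K}+2KU$, which is at most $3KU$ once $t\geq K\ln(2H)$. The plan $P$ of the next round satisfies
$$
\langle c,P\rangle-\OT(c)\leq\langle s,P\rangle\leq\OT(\hat s)\leq K\,\OT(s)\leq3K^2U .
$$

It remains to bound the potentials. Given $(i,j)$, choose $i',j'$ such that an optimal integer plan charges $(i,j')$ and $(i',j)$. These two slacks are at most $\OT(s)$, hence
$$
s_{ij}\leq s_{ij}+s_{i'j'}\leq s_{ij'}+s_{i'j}+4H\leq2\,\OT(s)+4H=\bigO((H+K)U).
$$
Since $u_1=0$, the same bound follows for $v$, and then for $u$. For the last claim, $\langle c',P\rangle-\OT(c')$ is an integer in $[0,1)$.
\end{proof}

\section{Small Pivot Networks for Spread Sources}\label{sec:spread}

\subsection{Spread Point Clouds}

Let $\Omega\subset\Z^d$ be a box of side $\Delta$, that is, an integer translate of $\llbracket0,\Delta-1\rrbracket^d$. A \emph{simplex} is the convex hull of affinely independent points of $\R^d$, and may have any dimension from $0$ to $d$. The following condition says that no simplex contains much more than its share of the points.

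\begin{definition}\label{def:spread}
A family $x_1,\dots,x_n\in\Omega$ is \emph{$\kappa$-spread}, where $\kappa\geq1$, if for every simplex $\Sigma$,
$$
\#\{i:x_i\in\Sigma\}\leq\kappa\left(1+N\,\frac{\#(\Sigma\cap\Z^d)}{\Delta^d}\right).
$$
\end{definition}

Every family is $N$-spread, so we always assume $\kappa\leq N$.

\begin{example}[Histograms]\label{ex:histogram}
If the $x_i$ are distinct and $N\geq\Delta^d$, the family is $1$-spread.
\end{example}

The next lemma applies to samples from a density bounded by $B$ on the unit cube, rounded to an arbitrarily fine grid.

\begin{lemma}\label{lemma:random}
Let $x_1,\dots,x_n$ be independent random points of $\Z^d$ with $\Prob(x_i=x)\leq B\Delta^{-d}$ for all $i$ and all $x\in\Omega$. Let $\delta\in(0,1)$. Outside an event of probability $\delta$, if all the points lie in $\Omega$ then they are $\kappa$-spread with
$$
\kappa=2B+6d^3\ln(2\Delta)+\ln(1/\delta).
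$$
\end{lemma}
\begin{proof}
A simplex is an intersection of $2d+1$ closed half-spaces. By Sauer's lemma, half-spaces have at most $(\Delta^d+1)^{d+1}$ traces on $\Omega$. There are therefore at most $(2\Delta)^{6d^3}$ sets $\Sigma\cap\Omega$. The number $Y$ of points in one of them is a sum of independent Bernoulli variables, so $\mathbb Ee^Y\leq e^{2\mathbb EY}$ and $\Prob(Y>2\mathbb EY+t)\leq e^{-t}$. Moreover $\mathbb EY\leq BN\,\#(\Sigma\cap\Z^d)/\Delta^d$. We conclude by a union bound with $t=6d^3\ln(2\Delta)+\ln(1/\delta)$.
\end{proof}

\subsection{Frames and Cores}

In the rest of this section $d$ is fixed, and we set
$$
\beta:=2^{d+1},\qquad\lambda:=4(d+1)\beta,\qquad q:=\lambda\,d!\,.
$$
For a non-empty $I\subset\llbracket1,n\rrbracket$, write $X_I:=\{x_i:i\in I\}$ and $i_0:=\min I$. Applying Lemma~\ref{lemma:greedy} of the appendix to $X_I-x_{i_0}$, we find in time $\bigO(\#I)$ affinely independent points $x_{i_0},\dots,x_{i_r}$ of $X_I$, with $r\leq d$, such that
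\begin{equation}\label{eqn:frame}
\forall i\in I,\qquad x_i=\sum_{l=0}^rt_lx_{i_l}\quad\text{for some }t\text{ with}\quad\sum_lt_l=1,\quad\sum_l|t_l|\leq\beta .
\end{equation}
We call these points the \emph{frame} of $I$. In particular, every affine function $g$ satisfies
\begin{equation}\label{eqn:affine}
\max_{i\in I}|g(x_i)|\leq\beta\max_l|g(x_{i_l})| .
\end{equation}

\begin{definition}\label{def:core}
The \emph{core} and the \emph{lattice size} of $I$ are
$$
\core(I):=\Bigl\{\sum_{l=0}^rt_lx_{i_l}:\sum_lt_l=1,\ t_l\geq\tfrac1{2(d+1)}\Bigr\},\qquad\Phi(I):=\#\bigl(\Z^d\cap\conv(X_I-X_I)\bigr).
$$
\end{definition}

The lattice size plays the role of a volume, but remains useful when $X_I$ is flat, as often happens on a grid.

\begin{lemma}\label{lemma:lattice}
Let $I$ be non-empty.
\begin{enumerate}
\item For any integer $t\geq1$, a translate of $t^{-1}\Z^d$ has at most $t^d\Phi(I)$ points in $\conv X_I$.
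\item The set $\core(I)$ contains at least $\Phi(I)$ points of $q^{-1}\Z^d$.
\item If $(x_i)$ is $\kappa$-spread, then $\#I\leq\kappa\bigl(1+\lambda^dN\Phi(I)/\Delta^d\bigr)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For 1, split the translate into $t^d$ cosets of $\Z^d$. Two points of $\conv X_I$ in the same coset differ by an element of $\Z^d\cap\conv(X_I-X_I)$, so each coset contributes at most $\Phi(I)$ points.

For 2, let $\bar x$ be the centroid of the frame. It belongs to $q^{-1}\Z^d$, since $(d+1)!$ divides $q$. By \eqref{eqn:frame}, each $w\in\Z^d\cap\conv(X_I-X_I)$ can be written $\sum_lt_lx_{i_l}$ with $\sum_lt_l=0$ and $|t_l|\leq2\beta$. The barycentric coordinates of $\bar x+w/q$ are thus at least $\frac1{d+1}-\frac{2\beta}\lambda=\frac1{2(d+1)}$, and these $\Phi(I)$ points lie in the core.

For 3, let $\Sigma$ be the simplex of the frame dilated by $\lambda$ about $\bar x$. It consists of the points whose barycentric coordinates are at least $(1-\lambda)/(r+1)$. This number is below $-\beta$, so $X_I\subset\Sigma$. The inverse dilation maps $\Sigma\cap\Z^d$ injectively into $\conv X_I$ and into a translate of $\lambda^{-1}\Z^d$. By 1, $\#(\Sigma\cap\Z^d)\leq\lambda^d\Phi(I)$, and Definition~\ref{def:spread} applies.
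\end{proof}

\subsection{Merging and Refining Blocks}

We will use only the following property, which holds for all slack matrices of the quadratic cost.

\begin{assumption}\label{ass:affine}
The matrix $s$ has non-negative integer entries, each computable in constant time. For all columns $j,j'$ there is an affine function $g$ on $\R^d$ with $s_{ij'}-s_{ij}=g(x_i)$ for every $i$.
\end{assumption}

A \emph{block of level $\tau$} is a pair $(I,J)$ of non-empty sets such that $s\leq\tau$ on $I\times J$. Its core is $\core(I)$. Blocks whose cores meet can be merged at the price of a constant factor in the level, however many they are. This is where the non-negativity of $s$ is used.

\begin{lemma}\label{lemma:merge}
Under Assumption~\ref{ass:affine}, let $(I_1,J_1),\dots,(I_k,J_k)$ be blocks of level $\tau$ whose cores have a common point. Then $(\bigcup_lI_l,\bigcup_lJ_l)$ is a block of level $\lambda\tau$.
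\end{lemma}
\begin{proof}
Let $\zeta$ be the common point. It suffices to bound $s$ on $I_1\times J_2$. Take $j'\in J_2$ and any $j\in J_1$, and let $g$ be affine with $g(x_i)=s_{ij'}-s_{ij}+\tau$ for all $i$. We have
$$
g(x_i)\geq s_{ij'}\geq0\quad(i\in I_1),\qquad g(x_i)\leq2\tau\quad(i\in I_2).
$$
Since $\zeta\in\conv X_{I_2}$, we get $g(\zeta)\leq2\tau$. But $\zeta$ is also an average of the frame of $I_1$ with weights at least $\frac1{2(d+1)}$, and $g\geq0$ on this frame. Hence $0\leq g\leq4(d+1)\tau$ on the frame of $I_1$. By \eqref{eqn:affine}, $s_{ij'}\leq g(x_i)\leq\lambda\tau$ for all $i\in I_1$.
\end{proof}

We now cover the small entries of a block by blocks of much lower level. For an integer $T\geq1$, set
$$
M:=\lambda^T,\qquad A:=\lambda^{4(d+1)} .
$$
The point of the next lemma is that the level decreases exponentially in $T$, while the total lattice size grows only linearly in $T$.

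\begin{lemma}\label{lemma:refine}
Under Assumption~\ref{ass:affine}, let $(I,J)$ be a block of level $\sigma>0$. With $(\#I+\#J)M^{\bigO(1)}$ arithmetic operations, one can compute blocks $(I',J')$ of level $\sigma/M$, called its \emph{children}, with $I'\subset I$ and $J'\subset J$, such that:
\begin{enumerate}
\item the sets $J'$ are pairwise disjoint;
\item every $(i,j)\in I\times J$ with $s_{ij}\leq\sigma/M^2$ belongs to some $I'\times J'$;
\item $\sum\Phi(I')\leq ATq^d\,\Phi(I)$, where the sum runs over the children.
\end{enumerate}
\end{lemma}
\begin{proof}
\step{1}{Grouping similar columns}
Let $x_{i_0},\dots,x_{i_r}$ be the frame of $I$. Partition $J$ according to the vector $(\lfloor M^2s_{i_lj}/\sigma\rfloor)_{l=0}^r$. There are at most $(M^2+1)^{d+1}<A^T$ classes. By \eqref{eqn:affine}, two columns $j,j'$ of the same class satisfy $|s_{ij}-s_{ij'}|\leq\beta\sigma/M^2$ for all $i\in I$. For each class $J'$, choose $j'\in J'$ and set
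$$
I':=\{i\in I:s_{ij'}\leq2\beta\sigma/M^2\}.
$$
Let $\mathcal L_0$ be the list of the pairs $(I',J')$ with $I'\neq\varnothing$. They are blocks of level $3\beta\sigma/M^2\leq\lambda\sigma/M^2$, and they satisfy 1 and 2.

\step{2}{Merging}
For $t=0,1,\dots$, proceed as follows. As long as $\mathcal L_t$ contains $A$ blocks whose cores have a common point, remove them and put their merger into $\mathcal L_{t+1}$. The blocks that remain in $\mathcal L_t$ are declared children. Properties 1 and 2 are preserved.

The list $\mathcal L_t$ receives fewer than $A^{T-t}$ blocks, so $\mathcal L_T$ is empty. By Lemma~\ref{lemma:merge}, the blocks of $\mathcal L_t$ have level $\lambda^{t+1}\sigma/M^2$, which is at most $\sigma/M$ for $t\leq T-1$.

Altogether we handle $M^{\bigO(1)}$ blocks and compute one frame for each. As $A$ is a constant, we may examine all their $A$-tuples. Each examination is a linear programme of bounded size, which gives the operation count.

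\step{3}{Packing the cores}
A point lies in the cores of fewer than $A$ children from each list, hence in at most $AT$ cores in total. All these cores are contained in $\conv X_I$. By items 2 and 1 of Lemma~\ref{lemma:lattice},
\[
\sum\Phi(I')\leq\sum\#\bigl(\core(I')\cap q^{-1}\Z^d\bigr)\leq AT\,\#\bigl(\conv X_I\cap q^{-1}\Z^d\bigr)\leq ATq^d\,\Phi(I).\qedhere
\]
\end{proof}

\subsection{Construction of the Network}

Iterating Lemma~\ref{lemma:refine} gives our main structural result.

\begin{theorem}\label{thm:network}
Fix $d$. Let $(x_i)$ be $\kappa$-spread and let $s$ satisfy Assumption~\ref{ass:affine}. Suppose that the coordinates of the $x_i$ and the entries of $s$ are bounded in absolute value by a given integer $\sigma_0=N^{\bigO(1)}$. Then a pivot network for $s$ of distortion
$$
K:=\lambda^{2\lceil\sqrt{\ln N}\rceil}=N^{o(1)}
$$
can be constructed deterministically in time $\kappa N\exp\bigl(\bigO(\sqrt{\log N}\log\log N)\bigr)=\kappa N^{1+o(1)}$. The algorithm does not need to know $\kappa$.
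\end{theorem}
\begin{proof}
Take $T:=\lceil\sqrt{\ln N}\rceil$, so that $K=M^2$. We build a tree of blocks with integer labels. The root is $(\llbracket1,n\rrbracket,\llbracket1,m\rrbracket)$, with label $\sigma_0$. A node with label $\sigma\geq1$ has the children given by Lemma~\ref{lemma:refine}, with label $\lfloor\sigma/M\rfloor$. Nodes with label $0$ are leaves. Since $s$ has integer entries, the label of each node is a level for it. Every node becomes a pivot, with tolls $\alpha_i=\sigma$ and $\bar\alpha_j=0$.

Clearly $\hat s\geq s$. Given $(i,j)$, let $\sigma$ be the label of the deepest node containing this pair. Either $\sigma=0$, or $s_{ij}>\sigma/M^2$ by item 2 of Lemma~\ref{lemma:refine}. In both cases $\hat s_{ij}\leq\sigma\leq Ks_{ij}$.

At depth $h$ the sets $J$ are disjoint and non-empty, so there are at most $m$ nodes and $\sum\#J\leq m$. The root has lattice size at most $(2\Delta)^d$, so the lattice sizes at depth $h$ sum to at most $(2\Delta)^d(ATq^d)^h$. Item 3 of Lemma~\ref{lemma:lattice} yields
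$$
\sum_{\text{depth }h}(\#I+\#J)\leq m+\kappa m+\kappa N(2\lambda)^d(ATq^d)^h .
$$
The depth is at most $1+\log_M\sigma_0=\bigO(\sqrt{\log N})$, and $ATq^d=\bigO(\sqrt{\log N})$. This bounds the size of the network. The running time is larger by a factor $M^{\bigO(1)}=\exp(\bigO(\sqrt{\log N}))$, since all computations involve rationals of $\bigO(\log N)$ bits.
\end{proof}

\section{Exact Plans in Almost-Linear Time}\label{sec:exact}

\subsection{Fixed Dimension and Arbitrary Targets}

We can now solve the quadratic problem exactly, with no assumption on the position of the targets.

\begin{theorem}\label{thm:fixed}
Fix $d\geq1$. Let $(x_i)$ be $\kappa$-spread and let $y_1,\dots,y_m\in\Z^d$ be arbitrary. Suppose that all coordinates and masses are bounded by $N^{\bigO(1)}$. Then an optimal integer plan for $\W_2^2(\mu,\nu)$ can be computed deterministically in time $\kappa N^{1+o(1)}$.
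\end{theorem}
\begin{proof}
By \eqref{eqn:shift}, the costs $\|x_i-y_j\|^2$ and $c_{ij}':=-x_i\cdot y_j$ have the same optimal plans. Take $K$ as in Theorem~\ref{thm:network}, $\Lambda:=3K^2U+1$ and $c:=\Lambda c'$. Every slack matrix of $c$ satisfies Assumption~\ref{ass:affine}, because
$$
s_{ij'}-s_{ij}=\Lambda\,x_i\cdot(y_j-y_{j'})+v_j-v_{j'} .
$$
Those that occur in Proposition~\ref{prop:boost} have entries bounded by $N^{\bigO(1)}$. We apply that proposition with the networks of Theorem~\ref{thm:network}.
\end{proof}

By Example~\ref{ex:histogram}, the time is $N^{1+o(1)}$ whenever the source is a histogram with at most $N$ bins. Since dilating one cloud does not change the optimal plans, the target may live on a much finer grid than the source. By Lemma~\ref{lemma:random}, the same bound holds with probability $1-1/N$ for a rounded sample from a bounded density on a cube. In that case the masses and the target may even be chosen after seeing the sample.

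\begin{remark}
Let $\nu$ be a pivot measure with spread support, and let $\mu_1,\mu_2$ be arbitrary discrete measures with polynomially bounded integer data. Applying Theorem~\ref{thm:fixed} twice and gluing gives a generalised geodesic based on $\nu$ in time $\kappa N^{1+o(1)}$. When the two optimal plans are unique and induced by maps, this computes the $\nu$-based Wasserstein distance $\W_\nu(\mu_1,\mu_2)$ recalled in \cite[Section 2.2]{TCD25}. The pivot therefore need not lie on a line for the computation to be almost linear.
\end{remark}

\subsection{Arbitrary Dimension by Slicing}

We turn to points of $\R^D$, with no restriction on $D$, and take $N=n+m$. As the inputs are now real, a preprocessing phase uses real arithmetic, square roots, and rounding of numbers of size $N^{\bigO(1)}$, each at unit cost. The assumption on the source concerns only its projections.

\begin{assumption}\label{ass:source}
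The points $x_1,\dots,x_n\in\R^D$ are independent, and there is $B\geq1$ such that:
\begin{enumerate}
\item the orthogonal projection of each $x_i$ on any subspace of dimension $r\geq1$ has a density bounded by $B^r$;
\item $\Prob(|\theta\cdot x_i|>t)\leq2e^{-t/B}$ for every unit vector $\theta$ and $t>0$.
\end{enumerate}
\end{assumption}

\begin{example}
The standard Gaussian law satisfies Assumption~\ref{ass:source} with an absolute constant $B$. So does any cloud of the unit ball perturbed by independent $\mathcal N(0,\sigma^2I_D)$ noise, with $B$ depending only on $\sigma$. In fixed dimension, any bounded density with compact support is admissible.
\end{example}

On the target side, we ask for a low-dimensional set that is locally close to subspaces of bounded dimension.

\begin{assumption}\label{ass:target}
The points $y_1,\dots,y_m$ are deterministic and belong to a subset $\Man$ of the unit ball of $\R^D$. There are positive integers $k,H_0,H_1,\dots$ such that for all $h\in(0,1]$:
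\begin{enumerate}
\item any subset of $\Man$ with mutual distances greater than $h$ has at most $H_0h^{-k}$ points;
\item for all $y\in\Man$ and $\ell\geq1$, the set $\{y'\in\Man:\|y'-y\|\leq h\}$ lies within distance $H_\ell h^\ell$ of a linear subspace of dimension at most $H_\ell$.
\end{enumerate}
\end{assumption}

\begin{example}
Any compact $\mathcal C^\infty$ submanifold of dimension $k$ contained in the unit ball is admissible. Indeed, for small $h$ the set in item 2 is parametrised by a subset of the tangent ball of radius $h$. The Taylor polynomial of degree $\ell-1$ of this parametrisation takes values in the span of its $\binom{k+\ell-1}{k}$ coefficients, and the remainder is $\bigO(h^\ell)$. The constants depend on the volume of $\Man$, on the radius of these charts and on the norms of their derivatives, but not on $D$. Finite unions of such manifolds are admissible as well, and so is the unit ball of $\R^k$.
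\end{example}

The algorithm below is not given $\Man$, and the targets may be distributed on $\Man$ in any way. Random targets that are independent of the source are covered by conditioning.

\begin{theorem}\label{thm:high}
Fix $\varepsilon>0$ and an integer $\gamma\geq1$. Under Assumptions~\ref{ass:source} and~\ref{ass:target}, with $U\leq N^\gamma$, there is a deterministic algorithm with the following properties, with probability $1-\bigO(1/N)$ over the source.
\begin{enumerate}
\item It runs in time $\bigO(DN^{1+\varepsilon})$ and returns a coupling of cost at most $\W_2^2(\mu,\nu)+N^{-\gamma}$.
\item If all the masses $a_i,b_j$ equal one and $\|y_j-y_{j'}\|\geq N^{-\gamma}$ for $j\neq j'$, then the optimal permutation is unique and the algorithm returns it.
\end{enumerate}
The implied constants depend only on $\varepsilon,\gamma,B,k$ and $(H_\ell)$, and not on $D$.
\end{theorem}
\begin{proof}
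Instances of bounded size can be solved directly, so we assume that $N$ is large. Set $\Gamma:=N^{\gamma+6}$ and $h:=N^{-\varepsilon/(2k)}$. Fix $\ell\geq2k(\gamma+6)/\varepsilon$, so that $h^\ell\leq1/\Gamma$, and let $d:=\min(H_\ell,D)$.

\step{1}{Choosing the slices}
Repeatedly pick an unassigned target, and group it with all unassigned targets within distance $h$. By Assumption~\ref{ass:target}, this gives a partition $J^1,\dots,J^G$ with $G\leq\min(m,H_0N^{\varepsilon/2})$, and each group lies within $H_\ell/\Gamma$ of a subspace of dimension $d$. Apply item 2 of Lemma~\ref{lemma:greedy} to each group, and complete the basis if necessary. We obtain matrices $\Theta_g\in\R^{D\times d}$ with orthonormal columns such that
$$
y_j=\Theta_g\Theta_g^\top y_j+e_j,\qquad\|e_j\|=\bigO(1/\Gamma)\qquad(j\in J^g).
$$
Rounding coordinatewise, define
$$
\xi_i^g:=\lfloor\Gamma\Theta_g^\top x_i\rfloor,\qquad w_j:=\lfloor\Gamma\Theta_g^\top y_j\rfloor,\qquad c_{ij}':=-\xi_i^g\cdot w_j\qquad(j\in J^g).
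$$
Computing the groups and all the vectors $\xi_i^g,w_j$ takes time $\bigO(DNG)$.

\step{2}{The slices are accurate and spread}
Let $\varrho:=\lceil3B\ln N\rceil$. The columns of the $\Theta_g$ and the directions of the non-zero $e_j$ are at most $(d+1)N$ deterministic unit vectors $\theta$. With probability $1-\bigO(1/N)$, we have $|\theta\cdot x_i|\leq\varrho$ for all of them and all $i$. On this event,
\begin{equation}\label{eqn:accuracy}
\bigl|x_i\cdot y_j+c_{ij}'/\Gamma^2\bigr|=\bigO(\varrho/\Gamma)\leq N^{-\gamma-5},
\end{equation}
and all the $\xi_i^g$ lie in the centred box of side $\Delta:=2\varrho\Gamma+1$. Each point $\xi_i^g$ takes any given value with probability at most $(B/\Gamma)^d\leq(3B\varrho)^d\Delta^{-d}$. We apply Lemma~\ref{lemma:random} with $\delta=N^{-2}$ to each $g$. With probability $1-\bigO(1/N)$, all the clouds $(\xi_i^g)_i$ are $\kappa$-spread with $\kappa=(\log N)^{\bigO(1)}$.

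\step{3}{Assembling the slices}
Take $K$ as in Theorem~\ref{thm:network} and $c:=(3K^2U+1)c'$. For any slack matrix of $c$, the submatrix with columns in $J^g$ satisfies Assumption~\ref{ass:affine} for the cloud $(\xi_i^g)_i$. The union of the $G$ networks given by Theorem~\ref{thm:network} has distortion $K$ for the whole matrix. Proposition~\ref{prop:boost} yields an integer plan that is optimal for $c'$, in time $\kappa GN^{1+o(1)}=\bigO(N^{1+\varepsilon})$. By \eqref{eqn:accuracy}, the associated coupling has cost at most $\W_2^2(\mu,\nu)+4N^{-\gamma-5}$. This proves 1.

\step{4}{Exactness}
We use the classical isolation argument, as in \cite{BV06}. In the setting of 2, the output is a permutation $\pi$ for which $\sum_i\|x_i-y_{\pi(i)}\|^2$ is within $\eta:=4N^{-\gamma-4}$ of the minimum. Suppose that two distinct permutations have this property. They send some $i$ to distinct indices $j,j'$. Let $F_{ij}$ be the least cost of matching the sources other than $i$ to the targets other than $j$. Then
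$$
\bigl|F_{ij}+\|x_i-y_j\|^2-F_{ij'}-\|x_i-y_{j'}\|^2\bigr|\leq\eta .
$$
The numbers $F_{ij},F_{ij'}$ do not depend on $x_i$. Given the other sources, this inequality confines the projection of $x_i$ on the direction of $y_j-y_{j'}$ to an interval of length $\eta/\|y_j-y_{j'}\|\leq4N^{-4}$. Summing over $(i,j,j')$, the probability is at most $4B/N$. Outside this event, only one permutation is within $\eta$ of the minimum, which proves 2.
\end{proof}

\section{Midpoint Pivots: Other Exponents and Growing Dimension}\label{sec:midpoints}

When both clouds are spread, a simpler construction works for all $p>1$, with a much better dependence on the dimension and on the accuracy. Along an optimal plan, a pair of points is determined by its midpoint. This is the Monge--Mather shortening principle \cite[Chapter 8]{Vil09}, and it also underlies the treatment of the pivot in \cite[Section 4.2]{TCD25}. We use an approximate version to count the pairs of dyadic cubes that carry a small slack.

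\begin{theorem}\label{thm:p}
Fix a rational $p>1$, and let $d$ be arbitrary. Suppose that $(x_i)$ and $(y_j)$ are both $\kappa$-spread in $\llbracket0,\Delta-1\rrbracket^d$, and let $\eta\in(0,1)$. A coupling whose cost for $\|x-y\|^p$ is at most $\W_p^p(\mu,\nu)+\eta$ can be computed deterministically in time
$$
\bigl(2^{\bigO(d)}\kappa^2N\bigr)^{1+o(1)}\log^{\bigO(1)}(2\Delta U/\eta),
$$
with constants depending only on $p$. If $p$ is an even integer and $\eta<1/U$, this coupling is optimal.
\end{theorem}
\begin{proof}
We may assume that $\Delta$ is a power of two, at the price of a factor $2^d$ in $\kappa$. Let $\Lambda:=\Delta\lceil28/\eta\rceil$ and $c_{ij}:=\lfloor\Lambda\|x_i-y_j\|^p\rfloor$. We construct a network of distortion $3$ for any slack matrix $s$ of $c$. Proposition~\ref{prop:boost} then gives an integer plan whose normalised excess cost is at most $(27+1)/\Lambda\leq\eta$. For even $p$ this excess is a multiple of $1/U$, whence the last claim.

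\step{1}{A four-point estimate}
Set $\Psi(z,e):=\|z+e\|^p+\|z-e\|^p-2\|z\|^p$. By Lemma~\ref{lemma:power}, it is comparable to $(\|z\|+\|e\|)^{p-2}\|e\|^2$, an increasing function of $\|e\|$. Given pairs $(i,j)$ and $(i',j')$, put
$$
z:=x_i-y_j,\quad z':=x_{i'}-y_{j'},\quad\bar z:=\frac{z+z'}2,\quad e:=\frac{z-z'}2,\quad w:=\frac{x_i+y_j}2-\frac{x_{i'}+y_{j'}}2 .
$$
Then $x_i-y_{j'}=\bar z+w$ and $x_{i'}-y_j=\bar z-w$. The potentials cancel, and we obtain
\begin{equation}\label{eqn:four}
\bigl|s_{ij}+s_{i'j'}-s_{ij'}-s_{i'j}-\Lambda\bigl(\Psi(\bar z,e)-\Psi(\bar z,w)\bigr)\bigr|\leq2 .
\end{equation}

\step{2}{The network}
A \emph{cell} of side $r$ is a pair of dyadic cubes of side $r$, containing non-empty sets $I$ of sources and $J$ of targets respectively. Fix $(i_0,j_0)\in I\times J$, and set
$$
R:=r\sqrt d,\qquad\rho:=R+\|x_{i_0}-y_{j_0}\|,\qquad t_{ij}:=s_{ij_0}+s_{i_0j}-s_{i_0j_0}.
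$$
For two pairs of the same cell we have $\|e\|,\|w\|\leq R$ and $\rho/3\leq R+\|\bar z\|\leq3\rho$. Moreover $\Lambda\rho^{p-2}R^2\geq\Lambda R^2/\rho\geq1/2$, which absorbs the rounding error in \eqref{eqn:four}. We can therefore compute an integer $\omega=\bigO(\Lambda\rho^{p-2}R^2)$ such that $|s-t|\leq\omega$ on $I\times J$. For $r=1$ we have $s=t$ on the cell, and we take $\omega=0$.

The matrix $t$ is a function of $i$ plus a function of $j$, so its minimum $t^*$ is found with $\bigO(\#I+\#J)$ evaluations of $s$. There are two cases.
\begin{itemize}
\item If $t^*\geq2\omega$, then $s\geq\omega$ and $s\leq t+\omega\leq3s$ on the cell. We write $t_{ij}+\omega=\alpha_i+\bar\alpha_j$ with $\min_i\alpha_i=0$. These tolls are non-negative, and the cell becomes a pivot.
\item Otherwise the cell is called \emph{tight}. It contains a pair with $s_{ij}\leq3\omega$, which we call its witness. We subdivide it into at most $4^d$ cells of side $r/2$.
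\end{itemize}
Starting from the cell of side $\Delta$, we obtain a network of distortion $3$.

\step{3}{There are at most $2^{\bigO(d)}(\Delta/r)^d$ tight cells of side $r$}
Consider two tight cells of side $r$ whose witnesses have midpoints in the same half-open dyadic cube of side $r$, so that $\|w\|\leq R$. We claim that $\|e\|=\bigO(R)$. Assume $\|e\|\geq R$, and let $E:=\|\bar z\|+\|e\|$. Since $s_{ij'},s_{i'j}\geq0$, \eqref{eqn:four} and the bounds on the witnesses give
$$
E^{p-2}\|e\|^2=\bigO\Bigl(R^2\bigl[(R+\|\bar z\|)^{p-2}+(R+\|z\|)^{p-2}+(R+\|z'\|)^{p-2}\bigr]\Bigr).
$$
The three bases on the right lie in $[R,2E]$, which proves the claim for $p\geq2$. If $p<2$ and $\|e\|\leq\|\bar z\|/2$, they are at least $E/3$, and the claim follows again. In the remaining case $E\leq3\|e\|$, and the estimate gives $\|e\|^p=\bigO(R^p)$.

Hence $x_i-x_{i'}=w+e$ and $y_j-y_{j'}=w-e$ have norm $\bigO(r\sqrt d)$. By comparing volumes, a ball of this radius meets $2^{\bigO(d)}$ dyadic cubes of side $r$. Each of the $(\Delta/r)^d$ cubes of midpoints thus accounts for $2^{\bigO(d)}$ tight cells.

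\step{4}{Total size}
Call $\#I+\#J$ the weight of a cell. A dyadic cube of side $r$ is contained in a translate of the simplex $\{x\geq0:\sum_lx_l\leq d(r-1)\}$, which has $\binom{dr}{d}\leq(3r)^d$ lattice points. So a cell of side $r$ has weight at most $2\kappa(1+N(3r/\Delta)^d)$.

Let $r_0\geq1$ be the least power of two with $N(r_0/\Delta)^d\geq1$. For each $r\geq r_0$, Step 3 bounds the total weight of the tight cells of side $r$ by $2^{\bigO(d)}\kappa N$. If $r_0>1$, there are at most $2^{\bigO(d)}N$ tight cells of side $r_0$, each of weight $2^{\bigO(d)}\kappa$. They contain $2^{\bigO(d)}\kappa^2N$ pairs altogether. Their descendants of a given side are disjoint rectangles, and $\#I+\#J\leq2\,\#I\,\#J$, so these have total weight $2^{\bigO(d)}\kappa^2N$ as well.

Subdivision multiplies the weight by at most $2^d$. All visited cells therefore have total weight $2^{\bigO(d)}\kappa^2N\log(2\Delta)$. This bounds the construction time, up to a polynomial in $d$ and in the number of bits.
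\end{proof}

By Example~\ref{ex:histogram} and Lemma~\ref{lemma:random}, the time is $N^{1+o(1)}$ for two histograms, and with high probability for two rounded samples from densities bounded by $N^{o(1)}$ on the unit cube, as soon as $d=o(\log N)$ and $\Delta U/\eta=N^{\bigO(1)}$. The proof does not cover $p=1$, for which Lemma~\ref{lemma:power} fails.

\section{A Barrier for Arbitrary Sources}\label{sec:barrier}

Hopcroft's problem asks whether one of $n$ points of the plane lies on one of $m$ lines. It can be solved in time $\bigO((n+m)^{4/3})$ \cite{CZ22}, and we know of no published algorithm with a smaller exponent, even for integer data. Removing the factor $\kappa$ from Theorem~\ref{thm:fixed} for $d\geq4$ would make the integer version below almost linear. The reduction starts from the usual quadratic lifting of incidences, as in \cite{Eri00}.

\begin{prop}\label{prop:hopcroft}
Consider points $(f_i,g_i)$, $i\leq n$, and lines $\{(f,g):g=\sigma_jf+\tau_j\}$, $j\leq m$, with polynomially bounded integer parameters. Detecting an incidence reduces in linear time to computing $\W_2^2$ between two uniform clouds of $n+m+1$ points of $\Z^4$ with polynomially bounded coordinates.
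\end{prop}
\begin{proof}
After a translation, assume $f_i\geq1$. Let $H$ bound all the parameters in absolute value, and let $Q:=6(n+m+1)H^4$. We define sources with weights $\phi$ and targets with weights $\psi$:
$$
\begin{array}{ll@{\qquad}ll}
x_i=(f_i^2,f_ig_i,f_i,g_i),&\phi=g_i^2-1;&y_j=(-\sigma_j^2,2\sigma_j,-2\sigma_j\tau_j,2\tau_j),&\psi=\tau_j^2;\\
x_j'=(0,0,-\tau_j^2/Q,\tau_j),&\phi=\tau_j^2;&y_i'=((g_i^2+1)/Q,0,0,2g_i),&\psi=g_i^2+1;\\
x_0=(Q,0,0,0),&\phi=0;&y_0=(0,0,-Q,0),&\psi=0.
\end{array}
$$
The cost $\phi(x)+\psi(y)-x\cdot y$ differs from $\frac12\|x-y\|^2$ by a function of the source plus a function of the target. Up to an error of at most $2H^4/Q$ per entry, its values are:
$$
\begin{array}{c|ccc}
&y_l&y_l'&y_0\\\hline
x_i&(g_i-\sigma_lf_i-\tau_l)^2-1&(g_i-g_l)^2&g_i^2-1+Qf_i\\
x_j'&(\tau_j-\tau_l)^2&(\tau_j-g_l)^2+1&0\\
x_0&\tau_l^2+Q\sigma_l^2&0&0
\end{array}
$$
The errors add up to at most $1/3$ along a matching. If there is no incidence, all entries of the table are non-negative, and every matching costs at least $-1/3$. If point $i$ lies on line $j$, match $x_i\to y_j$, $x_j'\to y_0$ and $x_0\to y_i'$, and match $x_l\to y_l'$ and $x_l'\to y_l$ for the remaining sources. This matching costs at most $-2/3$. Finally, multiplying all points by $Q$ makes the coordinates integers.
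\end{proof}

\appendix
\section{Appendix}

\subsection{Reminders on Greedy Bases}

Given a finite subset $F$ of a Euclidean space, choose $v_1,v_2,\dots\in F$ successively so that $v_l$ maximises the distance $\delta_l$ to the span of $v_1,\dots,v_{l-1}$. Stop when $F$ is contained in the span. The following estimates are classical (compare \cite{BCD11}).

\begin{lemma}\label{lemma:greedy}
\begin{enumerate}
\item If the process stops after $r$ steps, every $v\in F$ can be written $\sum_lt_lv_l$ with $\sum_l|t_l|\leq2^r-1$.
\item If $F$ lies within distance $\eta$ of a linear subspace of dimension $r$, then it lies within distance $2^{r+1}\eta$ of the span of the vectors chosen in the first $r$ steps.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $(e_l)$ be the Gram--Schmidt orthonormalisation of $(v_l)$. The sequence $(\delta_l)$ is non-increasing, $e_l\cdot v_l=\delta_l$, and $|e_l\cdot v|\leq\delta_l$ for all $v\in F$. For $w=\sum_{l\leq k}t_lv_l$, taking the scalar product with $e_l$ gives $|t_l|\leq|e_l\cdot w|/\delta_l+\sum_{l'>l}|t_{l'}|$. By downward induction,
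$$
\sum_{l\leq k}|t_l|\leq(2^k-1)\max_{l\leq k}\frac{|e_l\cdot w|}{\delta_l}.
$$
Item 1 is the case $w\in F$. For item 2, we may assume that $v_{r+1}$ exists. The projections of $v_1,\dots,v_{r+1}$ on the subspace satisfy a linear relation with $\sum_l|t_l|=1$. The corresponding $w$ has norm at most $\eta$, so $1\leq2^{r+1}\eta/\delta_{r+1}$.
\end{proof}

\subsection{Second Differences of Powers of the Norm}

\begin{lemma}\label{lemma:power}
For $p>1$ and $e\neq0$, the ratio of $\|z+e\|^p+\|z-e\|^p-2\|z\|^p$ to $(\|z\|+\|e\|)^{p-2}\|e\|^2$ lies between two positive constants depending only on $p$.
\end{lemma}
\begin{proof}
By homogeneity, assume $\|z\|+\|e\|=1$. The eigenvalues of the Hessian of $\|\cdot\|^p$ at $x\neq0$ are among $p\|x\|^{p-2}$ and $p(p-1)\|x\|^{p-2}$, which are integrable along segments. By Taylor's formula, the second difference is comparable to
$$
\|e\|^2\int_{-1}^1(1-|t|)\,\|z+te\|^{p-2}\,\mathrm dt .
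$$
Since $\bigl|\|z\|-|t|\|e\|\bigr|\leq\|z+te\|\leq1$, the integral lies between $1$ and $\int_{-1}^1(1-|t|)\bigl|\|z\|-|t|\|e\|\bigr|^{p-2}\mathrm dt$. If $\|e\|\leq1/3$, the base of the last power is in $[1/3,1]$. Otherwise the last integral equals $\|e\|^{p-2}\int_{-1}^1(1-|t|)\bigl|t_0-|t|\bigr|^{p-2}\mathrm dt$ with $t_0=\|z\|/\|e\|\in[0,2]$. As $p-2>-1$, this integral is a positive continuous function of $t_0$.
\end{proof}

\subsection{Result Dependencies}

\begin{center}
\begin{tabular}{lcl}
Proposition~\ref{prop:flow}&$\longrightarrow$&Proposition~\ref{prop:boost}\\
Lemmas~\ref{lemma:lattice}, \ref{lemma:merge}, \ref{lemma:greedy}&$\longrightarrow$&Lemma~\ref{lemma:refine}\\
Lemmas~\ref{lemma:lattice}, \ref{lemma:refine}&$\longrightarrow$&Theorem~\ref{thm:network}\\
Proposition~\ref{prop:boost}, Theorem~\ref{thm:network}&$\longrightarrow$&Theorem~\ref{thm:fixed}\\
Proposition~\ref{prop:boost}, Theorem~\ref{thm:network}, Lemmas~\ref{lemma:random}, \ref{lemma:greedy}&$\longrightarrow$&Theorem~\ref{thm:high}\\
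Proposition~\ref{prop:boost}, Lemma~\ref{lemma:power}&$\longrightarrow$&Theorem~\ref{thm:p}
\end{tabular}
\end{center}

\end{document}
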